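\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{\sc Theorem}
\newtheorem{lema}{\sc Lemma}[section]
\newtheorem{defi}[lema]{\sc Definition}
\newtheorem{prop}[lema]{\sc Proposition}
\newtheorem{cor}[lema]{\sc Corollary}
\newtheorem{thm}[lema]{\sc Theorem}
\newtheorem{obs}[lema]{\sc Remark}
\newenvironment{dem}{\par\noindent{\em Proof: }}{$\;\;\Box$\par\medskip}
\newcommand{\Diff}{\mathrm{Diff}}
\numberwithin{equation}{section}

\begin{document}

\title{Simultaneous Continuation of Infinitely Many Sinks Along Hypersurfaces of Surface Diffeomorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $C^r$ surface diffeomorphism, $3\le r\le\infty$, with a homoclinic tangency of a dissipative saddle is accumulated by codimension one submanifolds of the space of all $C^r$ diffeomorphisms, along which infinitely many sinks continue simultaneously. Every smooth generic unfolding of a quadratic tangency of such a saddle crosses a Cantor set of these hypersurfaces. Along a path that leaves one of them, only finitely many of its sinks continue.
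\end{abstract}

\section{Introduction and statement of the main results.}

Let $M$ be a compact $C^\infty$ surface and let $\Diff^r(M)$ be the manifold of its $C^r$ diffeomorphisms. A periodic saddle with eigenvalues $|\lambda|<1<|\sigma|$ is {\em dissipative} if $|\lambda\sigma|<1$. A homoclinic tangency is {\em quadratic} if the two invariant curves have different curvatures at it. A one-parameter family {\em unfolds it generically} if the curves separate with nonzero speed.

By the theorems of Newhouse and Robinson (\cite{N74}, \cite{N79}, \cite{R}), such an unfolding contains maps with infinitely many sinks when the saddle is dissipative. Each sink survives small perturbations, but the admissible size of the perturbation depends on the sink. We ask how large a set of diffeomorphisms can carry all of them at once.

\begin{defi}\em
The sinks $s_i$ {\em continue simultaneously} along a connected set $\mathcal M\subset\Diff^r(M)$ if, for every $g\in\mathcal M$, the $s_i(g)$ are hyperbolic attracting periodic points of $g$ with pairwise distinct orbits, and each $s_i(g)$ has constant period and depends continuously on $g$. By the Implicit Function Theorem the dependence is then $C^1$.
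\end{defi}

Catsigeras, Cerminara and Enrich \cite{CCE} found submanifolds of $\Diff^3(M)$ along which infinitely many sinks continue. Their manifolds have infinite codimension, and they asked whether this is necessary. Our main result is that codimension one suffices.

\begin{teo}\label{t1}
Let $3\le r\le\infty$ and let $f_0\in\Diff^r(M)$ have a homoclinic tangency of a dissipative periodic saddle. Then every neighborhood $\mathcal N$ of $f_0$ contains an arc-connected $C^1$ submanifold $\mathcal M$, of codimension one in $\Diff^r(M)$, along which infinitely many sinks continue simultaneously.
\end{teo}

We deduce it from a statement about a given family.

\begin{teo}\label{t2}
Let $\{f_t\}$ be a $C^\infty$ family that unfolds generically, at $t=0$, a quadratic homoclinic tangency of a dissipative periodic saddle, and let $\varepsilon>0$. There are an open set $\mathcal U\subset\Diff^3(M)$, identified by a chart with the product of a Banach ball $\mathcal B$ and an interval, a Cantor set $J\subset(-\varepsilon,\varepsilon)$, and pairwise disjoint $C^1$ graphs $\mathcal M_t\subset\mathcal U$ over $\mathcal B$, depending continuously on $t\in J$ in the $C^1$ topology, such that for all $t\in J$:
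\begin{description}
\item[(A)] The family crosses $\mathcal M_t$ transversally at $f_t$.
\item[(B)] Infinitely many sinks $s_i$ continue simultaneously along $\mathcal M_t$. Their eigenvalues tend to zero as $i\to\infty$, uniformly on $\mathcal M_t$.
\item[(C)] Along a path in $\mathcal U$ that starts in $\mathcal M_t$ and is not contained in it, only finitely many of the $s_i$ continue.
\end{description}
\end{teo}

\begin{cor}\label{cor}
If a $C^\infty$ family with $d$ parameters contains a family as in Theorem \ref{t2}, then its parameter space contains a lamination by $C^1$ manifolds of dimension $d-1$, with infinitely many sinks continuing simultaneously along each leaf.
\end{cor}

The closest earlier result is due to Benedicks, Martens and Palmisano \cite{BMP}; see also \cite{MPT}. They obtain laminations of codimension {\em two} in finite dimensional $C^\infty$ unfoldings, assuming $|\lambda||\sigma|^3<1$ together with nonresonance and transversality conditions, and they remark that codimension one should not be expected. Martens and Palmisano \cite{MP} construct codimension one laminations along which a nonhyperbolic Cantor set persists, each leaf containing some map with infinitely many sinks. In another direction, Berger \cite{B}, Berger and Biebler \cite{BB} and Mints and Turaev \cite{MT} find generic or dense sets of finite dimensional families with infinitely many sinks on large sets of parameters. Here the family is not perturbed, and the same sinks persist on a hypersurface of the whole space.

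We describe the proof. As in \cite{BMP}, we do not use thickness. We pass from a tangency to a secondary tangency lying in the parameter window of a new sink, and repeat. This requires a resonance of the form $\lambda^m\Sigma^2\approx\mbox{const}$, where $\Sigma$ is the expansion along the orbit of the sink, outside the fold, and $m\to\infty$. It looks like a second equation on the diffeomorphism. We make it hold on a whole fixed ball, by constructing transversal homoclinic orbits whose expansion is uniformly close to a monomial $\lambda^{-N}\sigma^{-N'}$ with $N$ arbitrarily large.

Repeating such an orbit increases $N$, but it also multiplies the error $\theta$ in the logarithm of the expansion. To cancel the error we insert orbits that pass very near the fold. The logarithms of their expansions contain a term $\sigma^q\theta$, where $q$ is an integer at our disposal. If $\sigma<0$, a relatively short sum of powers $\sigma^q$ approximates any large constant, uniformly in $\sigma$. So a small proportion of inserted orbits corrects all the repetitions. This is carried out in Section \ref{s6}. The analytic tools of Sections \ref{s3} to \ref{s5} are variants of known ones: Shilnikov's cross coordinates as in \cite{GST}, the implicit formalism of Palis and Yoccoz \cite{PY}, and the rescaling of \cite{PT}.

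One question remains open here. Part (C) shows that codimension one is exact for the sinks that we construct. We do not decide whether some other infinite family of sinks can continue simultaneously on an {\em open} subset of $\Diff^r(M)$. Such an example would contradict, on surfaces, Palis' conjecture on the density of finitude of attractors \cite{P}.

\section{Reduction to a saddle with negative eigenvalues.}

We use the following rescaling theorem. See \cite{PT}, Chapter 3, Section 4, for linearizable saddles, and \cite{GST} for the general case.

\begin{thm}\label{resc}
Let $\{f_t\}$ be as in Theorem \ref{t2}. There are reparametrizations $t=t_n(a)\to0$, and coordinates depending on $n$ and $a$, in which return maps of $f_{t_n(a)}$ converge to $(x,y)\mapsto(0,y^2+a)$. The convergence is $C^3$ on compact sets of $(a,x,y)$.
\end{thm}

\begin{lema}\label{red}
For parameters $t$ arbitrarily near $0$, the map $f_t$ has a periodic saddle $P$ such that:
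\begin{description}
\item[(i)] For some period $p$ of $P$, the eigenvalues of $Df_t^p(P)$ satisfy $\lambda<0$, $\sigma<0$ and $|\lambda|\sigma^4<1$.
\item[(ii)] $P$ has a transversal homoclinic orbit, and a quadratic homoclinic tangency that the family unfolds generically.
\end{description}
\end{lema}

\begin{dem}
Let $Q_a(y)=y^2+a$ and let $z_0(a)$ be a point of period two. Its multiplier is $4(a+1)$. For $a=-2$ the orbit of $0$ is $0,-2,2,2,\dots$, and the iterated preimages of any point of $[-2,2]$ are dense in $[-2,2]$. Hence there are points $\zeta,\zeta'\ne z_0$, close to $z_0$, that are sent to $0$ and to $z_0$ respectively by iterates with nonzero derivative. They persist for $a$ near $-2$.

The preimages $z_{i+1}=\sqrt{z_i-a}$ converge, $C^1$ in $a$, to the positive fixed point $z_\infty(a)$. The function $Q_a^2(0)-z_\infty(a)$ vanishes at $a=-2$ with derivative $-8/3$. So for large $i$ the equation $Q_a^2(0)=z_i(a)$ has a simple root $a_*$ near $-2$. Thus, for a suitable $l$, the function $Q_a^l(y)-z_0(a)$ vanishes at $(a_*,\zeta)$, has there a nondegenerate critical point in $y$, and has nonzero derivative in $a$.

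The return maps of Theorem \ref{resc} have a saddle $P$ of period two near $(0,z_0)$. Its local invariant manifolds converge in $C^2$, jointly with the parameter, to a vertical and a horizontal segment. The height above $W^s_{loc}(P)$ of the $l$-th iterate of $W^u_{loc}(P)$ therefore converges in $C^2$ to the function above. This gives the tangency, and $\zeta'$ gives the transversal orbit. Finally $\sigma$ is near $-4$ and $\lambda$ tends to $0$. The product $\lambda\sigma$ is positive, being the product of two Jacobians of a diffeomorphism with connected domain.
\end{dem}

It is therefore enough to prove the following.

\begin{thm}\label{main}
The conclusion of Theorem \ref{t2} holds if $f_0$ has a saddle satisfying (i) and (ii).
\end{thm}

Until the end of Section \ref{s7} we write $f_*$ for this map $f_0$, and $f$ ranges over a small $C^3$ neighborhood of $f_*$. The positive constants $C,c$ depend only on this neighborhood and may change from line to line.

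\section{Local coordinates.}\label{s3}

An iterate of $f$ has {\em cross form} $(A,B)$ if it sends $(x_0,y_0)$ to $(x_1,y_1)$ when $y_0=A(x_0,y_1)$ and $x_1=B(x_0,y_1)$. We call $k$ iterates of $f^p$ near $P$ a {\em run}, and denote it by $P^k$.

\begin{lema}\label{run}
There is a chart at $P$, containing $[-2,2]^2$, in which the axes are the local invariant manifolds and, for large $k$, the run $P^k$ has the cross form
\begin{equation}\label{eqrun}
y_0=\sigma^{-k}y_1e^{\eta_1},\qquad x_1=\lambda^kx_0e^{\eta_2},\qquad (x_0,y_1)\in[-1,1]^2,
\end{equation}
with $\|\eta_i\|_{C^1}\le C|\sigma|^{-k}$ and $\|\eta_i\|_{C^2}\le C$. The chart and its inverse are uniformly bounded in $C^3$. The chart depends continuously on $f$ in the $C^2$ topology, and only on the restriction of $f$ to a small neighborhood $U$ of the orbit of $P$.
\end{lema}

\begin{dem}
Straighten the local invariant manifolds and linearize $f^p$ on each of them. Both operations are $C^3$, with uniform bounds. The function $u(x)=\prod_{i\ge0}\sigma^{-1}\partial_y(f^p)_2(\lambda^ix,0)$ is $C^2$. Let $\tilde u$ be its primitive vanishing at $0$, and replace $y$ by $y+\tilde u(x+y)-\tilde u(x)-\tilde u(y)$. This $C^3$ change fixes both axes pointwise and makes $\partial_y(f^p)_2(x,0)=\sigma$. Make the symmetric change in $x$, using $f^{-p}$, and dilate. We obtain $f^p(x,y)=(\lambda xe^{S_1},\sigma ye^{S_2})$, where $S_1,S_2$ are bounded in $C^2$ and vanish on both axes.

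Write the $i$-th point of the run as $(\lambda^ix_0e^{v_i},\sigma^{i-k}y_1e^{v_i'})$. Then $v_i$ is the sum of $S_1$ over the preceding points, and $-v_i'$ is the sum of $S_2$ over the $i$-th and following points, except the last. As a function of $(v,v',x_0,y_1)$, the $i$-th summand is $O(|\lambda|^i|\sigma|^{i-k})$ in $C^1$ and $O(|\lambda|^i+|\sigma|^{i-k})$ in $C^2$. Since $|\lambda\sigma|<1$, this fixed point equation is a contraction in the maximum norm, and its solution has the stated bounds.
\end{dem}

A {\em covector sequence} along an orbit is a sequence with $\xi_i=\xi_{i+1}\circ Df$.

\begin{defi}\label{loop}\em
A {\em loop} $W$ of length $n$ is a segment of a transversal homoclinic orbit going from $(0,y_W)$ to $(x_W,0)$ in $n$ iterates. Its {\em expansion} is $E(W)=\partial_y(f^n)_2(0,y_W)$. It is {\em $K$-regular} if, near it, $f^n$ has a cross form on $[-1/K,1/K]^2$ such that
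$$1/K\le|A|,|B|\le1,\qquad \|A\|_{C^2},\ \|B\|_{C^2},\ \big|D\log|A_y|\big|\le K,$$
and every covector sequence along one of the orbit segments so described satisfies
\begin{equation}\label{adj}
\textstyle\sum_{i=0}^n|\xi_i|\le K\big(|\xi_0(\partial_y)|+|\xi_n(\partial_x)|\big).
\end{equation}
In particular $|E(W)|=1/|A_y(0,0)|\ge1/K$. Loops defined on a set of maps are always required to vary continuously.
\end{defi}

\begin{obs}{Notation.}\em\
We describe orbits by words, read in the order of time. In a statement involving $K\ge2$ and runs of length at least $k_0$, the letter $\omega$ denotes any quantity bounded by $K^Ce^{-ck_0}$. A run is {\em $K$-long} if its length is at least $C_0\log K$. The constant $C_0$ is so large that each of the finitely many bounds $\omega$ in Sections \ref{s3} to \ref{s5} is less than $K^{-2}$, and as small as the arguments there require.
\end{obs}

\begin{lema}\label{conc}
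Let $V$ be a word in which at most $K$ loops, all $K$-regular, alternate with $K$-long runs. Then $V$ has a cross form, whose variable at each end ranges over $[-1/K,1/K]$ if that end is a loop and over $[-1,1]$ if it is a run. It satisfies the bounds on derivatives of Definition \ref{loop}, and (\ref{adj}), with $K^C$ in place of $K$. If the variables at the ends occupied by loops are of size $\omega$, then:
\begin{description}
\item[(a)] $1/A_y$ is $(1+\omega)$ times the product of the expansions of the loops and of the factors $\sigma^k$ of the runs.
\item[(b)] A run $P^k$ preceding a loop $W$ starts at height $\sigma^{-k}y_W(1+\omega)$, a function of $(x_0,y_1)$ with $C^2$ norm at most $K^C|\sigma|^{-k}$. A run $P^k$ following $W$ ends at abscissa $\lambda^kx_W(1+\omega)$, with $C^2$ norm at most $K^C|\lambda|^k$.
\item[(c)] If $V$ begins with a loop $W_1$ and ends with a loop $W_2$, it is a $K^C$-regular loop with $y_V=y_{W_1}(1+\omega)$ and $x_V=x_{W_2}(1+\omega)$.
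\end{description}
\end{lema}

\begin{dem}
The coordinates of the junction points solve the system formed by the cross forms $(A_i,B_i)$ of the pieces. The inner variables of the loops are values of the cross forms of the runs, and conversely. Substituting one group in the other gives a fixed point equation for the inner variables of the loops, with right side of $C^2$ norm $\omega$ in the maximum norm. So there is a unique solution, and these variables are $\omega$ in $C^2$. With (\ref{eqrun}) this gives the $C^2$ bounds, (b), and the end points in (c).

Let $J_1,J_2$ be the derivatives of the two groups of equations. Cramer's rule gives
$$A_y=\det(I-J_1J_2)^{-1}\textstyle\prod_i\partial_yA_i .$$
The matrix $J_1J_2$ has $O(K)$ rows and is $\omega$ in $C^1$, so the logarithm of the determinant is $\omega$ in $C^1$. This gives (a) and the bound on $D\log|A_y|$.

Covectors $\xi^x_0dx+\xi^y_0dy$ and $\xi^x_1dx+\xi^y_1dy$ at the two ends of a piece are related by
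$$\xi^x_0=B_x\xi^x_1-A_x\xi^y_0,\qquad \xi^y_1=A_y\xi^y_0-B_y\xi^x_1 .$$
The same substitution makes this linear system a contraction. So all junction covectors are bounded by $K^C$ times the boundary data in (\ref{adj}). A run satisfies (\ref{adj}) with a constant $C$, by the hyperbolicity of $P$. Summing over the pieces proves (\ref{adj}) for $V$.
\end{dem}

Use the exponential chart of $\Diff^3(M)$ at $f_*$. Choose a $C^\infty$ direction $X$ that unfolds the tangency generically and is supported outside $\overline U$. Write $f=(h,\mu)$, where $\mu$ is the coordinate along $X$ and $h$ lies in a ball $\mathcal B$ of a closed complement of $X$. Then $\lambda$, $\sigma$ and the chart at $P$ depend only on $h$.

Let $(z_i)_{i\in\mathbb Z}$ be an orbit of quadratic homoclinic tangency, and let $(\xi_i)$ be a nonzero covector sequence annihilating the common tangent lines. The splitting of the tangency is a $C^1$ function of $f$. Its differential is, up to a factor, the Melnikov functional
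$$\ell(v)=\textstyle\sum_{i\in\mathbb Z}\xi_{i+1}\big(\delta_vf(z_i)\big),$$
where $\delta_vf$ is the variation of $f$ in the direction $v$. If $\ell(X)\ne0$, the tangency persists locally exactly on a $C^1$ graph over $h$, tangent to $\ker\ell$.

\begin{defi}\em
A {\em fold} $F$ of length $n$ consists of a $C^1$ function $\mu_F$ on $\mathcal B$ and, for each map $(h,\mu_F(h))$, a segment of an orbit of quadratic tangency going from $(0,y_F)$ to $(x_F,0)$ in $n$ iterates, continuous in $h$. We write $(F_1,F_2)$ for $f^n$ near $(0,y_F)$, and we put $\beta_F=\frac12\partial_y^2F_2$ and $\gamma_F=\partial_xF_2$ at the tangency. The functional $\ell_F$ is normalized by taking the covector $dy$ at $(x_F,0)$. The fold is {\em $K$-regular} if, for all $h$,
$$e^n\le K,\qquad |\beta_F|,\ |\gamma_F|,\ |x_F|,\ |y_F|,\ |\ell_F(X)|\ge1/K.$$
The {\em hypersurface} of $F$ is the graph of $\mu_F$. Its {\em slabs} are the sets $S(F,\rho)=\{|\mu-\mu_F(h)|\le\rho\}$.
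\end{defi}

We start with a fold and a loop, given by (ii), whose end points have coordinates at most $1/4$ in modulus. The end points of all later folds and loops come from these by summably small relative changes, so their coordinates stay below $1/2$.

\begin{obs}\label{crude}\em
The derivatives of $f^n$ in $(x,y,\mu)$, up to order three, are bounded by $e^{Cn}$. The Implicit Function Theorem thus gives the following crude bounds. Let $W$ be a loop of length at most $L$, defined along the hypersurface of $F$, with $|E(W)|,|x_W|,|y_W|\ge e^{-L}$. Then $W$ continues to $S(F,e^{-CL})$ and is $e^{CL}$-regular there. For fixed $h$, the numbers $E(W),x_W,y_W$ vary in this slab by factors $1+O(e^{-L})$. Likewise, a sink of period at most $L$ with eigenvalues of modulus at most $1/2$ continues to such a slab, and its eigenvalues move by $O(e^{-L})$.
\end{obs}

\section{New tangencies and new transversal orbits.}\label{s4}

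In this section and the next, $F$ is a $K$-regular fold, $\beta=\beta_F$ and $\gamma=\gamma_F$. All given loops are $K$-regular on $S(F,1/K)$, and all runs are $K$-long. The run that follows $F$ is always $P^k$, and we work in $S(F,\rho)$ with $\rho=|\sigma|^{-k/2}$.

A {\em flat leaf} is a graph $y=\phi(x)$ over $[-1,1]$ with $\|\phi\|_{C^2}\le K^C|\sigma|^{-k}$. A word that begins with $P^k$ and ends with a loop defines the flat leaf $A(\cdot,0)\subset W^s(P)$. On this leaf the final ordinate has differential $w\,(dy-\phi'dx)$, with $w=1/A_y$. We call $w$ the {\em weight} of the leaf.

For a flat leaf put $\Delta_\phi=F_2-\phi\circ F_1$. For $|x|,|y-y_F|\le\omega$ we have
\begin{equation}\label{delta}
\partial_y^2\Delta_\phi=2\beta(1+\omega),\qquad\partial_x\Delta_\phi=\gamma(1+\omega),\qquad\|\Delta_\phi\|_{C^2}\le K^C .
\end{equation}
So $\Delta_\phi(0,\cdot)$ has one critical point $y_\phi=y_F+\omega$. Since $\ell_F(X)=\partial_\mu F_2(0,y_F)$, the critical value is
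\begin{equation}\label{crit}
\delta_\phi=\ell_F(X)(\mu-\mu_F)(1+\omega)-\phi(\bar x)\quad\mbox{for some }\bar x.
\end{equation}
If two leaves follow the same word $P^kW$ and leave $W$ at heights $z(x)$, $z_0(x)$ of size $\omega$, Lemma \ref{conc} gives
\begin{equation}\label{diff}
\phi-\phi_0=\frac{(z-z_0)(1+\omega)}{\sigma^kE(W)},\qquad|\phi'-\phi_0'|\le K^C\frac{\|z\|_{C^1}+\|z_0\|_{C^1}}{|\sigma^kE(W)|}.
\end{equation}

\begin{lema}\label{meln}
Let $f\in S(F,\rho)$ have a tangency that follows $FV_0FV_1\cdots FV_n$. Here the $V_i$ are words as in Lemma \ref{conc} that begin with a run, $V_n$ ends with a loop, and the others end with a run. Suppose that each passage through $F$ starts at distance $\omega$ from $(0,y_F)$. Suppose also that the covector at the end of the $i$-th passage is $w_i(dy+\omega\,dx)$, with all $w_i$ of the same sign. Then the Melnikov functional is $(\sum w_i)(\ell_F+\omega)$.
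\end{lema}

\begin{dem}
Enlarge each passage by $c_1k_0$ iterates of $f^p$ on both sides, where $k_0$ is the length of the shortest run. If $c_1$ is small, the orbit and the covectors divided by $w_i$ stay $\omega$-close, in this time interval, to those of $F$. The terms of $\ell_F$ outside the interval add up to $\omega$. So the interval contributes $w_i(\ell_F+\omega)$.

At its end the covector has norm $\omega|w_i|$, and at the start of the next interval it has norm $\omega|w_{i+1}|$. By (\ref{adj}), the terms in between add up to $\omega(|w_i|+|w_{i+1}|)$. The same estimate applies to $V_n$, at whose end $\xi(\partial_x)=0$. The two tails, on the local invariant manifolds, are geometric series bounded by $\omega|w_0|$ and $\omega|w_n|$.
\end{dem}

\begin{lema}\label{ext}
Given a loop $W$, there is a fold $F'=FP^kW$ with $\|\mu_{F'}-\mu_F\|_{C^1}\le\omega$ and
$$\mu_{F'}-\mu_F=\sigma^{-k}y_W(1+\omega)/\ell_F(X).$$
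The numbers $\beta_{F'},\gamma_{F'},\ell_{F'}(X)$ are $\sigma^kE(W)(1+\omega)$ times those of $F$.
\end{lema}

\begin{dem}
The leaf of $P^kW$ is $\phi=\sigma^{-k}y_W(1+\omega)$, with weight $\sigma^kE(W)(1+\omega)$. By (\ref{crit}), $\delta_\phi$ changes sign on each vertical segment of the slab, and its zeros are located as stated. A zero is a quadratic tangency, and (\ref{delta}) gives its coefficients. Lemma \ref{meln} gives its functional. Thus the zero set is closed and is locally a $C^1$ graph over $h$, with derivative $D\mu_F+\omega$. It is therefore a covering of the ball $\mathcal B$, and we take one sheet.
\end{dem}

\begin{lema}\label{cross}
Let $\phi_0,\phi$ be flat leaves, let $x=\chi(y)$ be a $C^1$ curve, and let $b,d$ be numbers. Put $G=d-\gamma b-\delta_{\phi_0}$. Suppose that $\beta G>0$, $|G|\le\omega$, and
$$\phi-\phi_0=d+\omega G,\qquad\chi=b+\omega G,\qquad|b|+|\chi'|+|\phi'-\phi_0'|\le K^C|G|.$$
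Then $y\mapsto\Delta_\phi(\chi(y),y)$ has two zeros $y=y_{\phi_0}\pm\sqrt{G/\beta}\,(1+\omega)$. Its derivative at them is $2\beta(y-y_{\phi_0})(1+\omega)$.
\end{lema}

\begin{dem}
By (\ref{delta}) the function equals $\beta(y-y_{\phi_0})^2(1+\omega)-G(1+\omega)$. Its derivative differs from that of $\Delta_{\phi_0}(0,\cdot)$ by at most $K^C|G|=\omega\sqrt{\beta G}$.
\end{dem}

Fix a loop $Y$. With respect to it we define
\begin{equation}\label{kappa}
E(F)=-\gamma x_Y/y_Y,\qquad\kappa^2=-4\beta y_Y^2/(\gamma x_Y).
\end{equation}
We assume that $\kappa^2>0$, and take $\kappa>0$. Extending $F$ by Lemma \ref{ext} multiplies $E(F)$ by $\sigma^kE(W)(1+\omega)$ and $\kappa$ by $1+\omega$.

\begin{prop}\label{gadget}
Let $F'=FP^kWP^{k'}W'$ be given by Lemma \ref{ext}. Let $m,q$ be integers with $P^m$ and $P^{k'+q}$ $K$-long and $|\sigma|^{|q|}\le K$. Put
$$\Sigma=\sigma^{k+k'}E(W),\qquad\psi=E(F)\Sigma\lambda^m,\qquad\Xi=\psi+\sigma^{-q}-y_{W'}/y_Y .$$
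Suppose that $|\psi|\le K$, $|\Xi|\ge1/K$ and $E(F)\Sigma\,\Xi>0$ along the hypersurface of $F'$. Then along it there are two loops $\Gamma$ following $YP^mFP^kWP^{k'+q}Y$. Their expansions have opposite signs, and
\begin{equation}\label{gad}
E(\Gamma)^2=\kappa^2E(Y)^4\sigma^{2m+2q}\,E(F)\Sigma\,\Xi\,(1+\omega).
\end{equation}
\end{prop}

\begin{dem}
Let $\phi_0$ be the leaf of $P^kWP^{k'}W'$, so that $\delta_{\phi_0}=0$. Let $\phi$ be the leaf of $P^kWP^{k'+q}Y$, and let $\chi$ be the arc of $W^u(P)$ given by $YP^m$. By Lemma \ref{conc}(b) and (\ref{diff}), Lemma \ref{cross} applies with
$$b=\lambda^mx_Y,\qquad d=(\sigma^{-q}y_Y-y_{W'})/\Sigma,\qquad G=y_Y\Xi/\Sigma .$$
Indeed $4\beta y_Y=\kappa^2E(F)$, so $\beta G>0$. The two zeros are transversal homoclinic points. The expansion is the product of three factors, each up to $1+\omega$: the expansion $E(Y)\sigma^m$ along $\chi$, the derivative $\pm2\sqrt{\beta G}$, and the weight $\Sigma\sigma^qE(Y)$ of $\phi$. Squaring gives (\ref{gad}).
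\end{dem}

\section{Approximation to the one-dimensional quadratic family.}\label{s5}

We now show that a resonance produces a sink and a new fold on the same hypersurface.

\begin{prop}\label{sink}
Let $W$ be a loop and let $m/3\ge C_0\log K$. Put $\Sigma=\sigma^{k+m}E(W)$ and $\psi=-\beta\gamma x_W\lambda^m\Sigma^2$. Suppose that $|\psi-1|\le\eta$ on $S(F,\rho)$, where $\eta\ge1/K$ is smaller than a fixed constant. Then, for some $n\le C\log(m/\eta)$ and $m'\le m$, there is a fold $F'$ following $(FP^kWP^m)^nFP^kWP^{m'}Y$ such that:
\begin{description}
\item[(A)] $\|\mu_{F'}-\mu_F\|_{C^1}\le\omega$, the ratio $\beta/\gamma$ changes by a factor $1+\omega$, the numbers $|\beta|,|\gamma|,|\ell_F(X)|$ increase, and
$$E(F')=2^n\lambda^{-m}E(Y)\,(x_Y/x_W)\,e^{O(n\eta)}.$$
\item[(B)] Along the hypersurface of $F'$ there is a sink following $FP^kWP^m$, with eigenvalues $O(\eta)$.
\item[(C)] This sink does not continue along any path that leaves $S(F,\rho)$.
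\end{description}
\end{prop}

\begin{dem}
Let $(A,B)$ be the cross form of $P^kWP^m$ and let $b=\lambda^mx_W$. Lemma \ref{conc} and the resonance give
\begin{equation}\label{AB}
\begin{gathered}
A_y=\Sigma^{-1}(1+\omega),\qquad|DA_y|\le K^C|\Sigma|^{-1},\\
B=b(1+\omega),\qquad\|B\|_{C^2}\le K^C|b|\le K^C\Sigma^{-2}.
\end{gathered}
\end{equation}
The map sending $y'$ to the critical point $y_\phi$ of the leaf $\phi=A(\cdot,y')$ is a contraction. Let $y_*$ be its fixed point, and put
$$\phi_*=A(\cdot,y_*),\qquad a=\beta\Sigma^2\delta_{\phi_*}-\psi .$$
The function $a$ is continuous on the slab. By (\ref{crit}), at the two ends of each vertical segment it has opposite signs and modulus larger than $1$.

\medskip\noindent{\em The sink.}
The return map $(x,y)\mapsto(x',y')$ is given by $\Delta_{A(\cdot,y')}(x,y)=0$ and $x'=B(F_1(x,y),y')$. Put $x=bv$ and $y=y_*+u/(\beta\Sigma)$, and multiply the first equation by $\beta\Sigma^2$. By (\ref{delta}) and (\ref{AB}), for $|a|\le1$ the return map is $\omega$-close in $C^1$, on the box $|v|\le2$, $|u|\le3$, to
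$$(v,u)\mapsto\big(1,\;u^2+a+\psi(1-v)\big).$$
For $|a|\le1/10$ it has a sink with eigenvalues $O(|a|)+\omega$. While $|a|\le1$ there is no fixed point on the boundary of the box, and a fixed point inside can be a sink only if $-0.8<a<0.3$. A path that leaves the slab reaches $|a|=1$, so this will prove (C).

\medskip\noindent{\em The stable leaves.}
Assume $|a|\le1/10$. Let $\phi_n$ be the leaf of $P^kWP^{m'}Y$, with $|m'-m/2|\le1$. We construct flat leaves $\phi_{n-1},\dots,\phi_0$, each a preimage of the previous one by $FP^kWP^m$, and numbers $u_i\ge0.8$, such that
\begin{equation}\label{ind}
\phi_i-\phi_*=d_i(1+\omega),\qquad|\phi_i'-\phi_*'|\le K^C|d_i|,\qquad d_i=u_i/(\beta\Sigma^2).
\end{equation}
By (\ref{diff}) this holds for $i=n$, with $u_n=\beta\Sigma\sigma^{m-m'}y_Y$. We choose the parity of $m'$ so that $u_n>0$. Then $1\le u_n\le e^{Cm}$.

Given $\phi_i$, apply Lemma \ref{cross} to $\phi_*$, $\phi_i$ and each vertical line $x=b(1+\omega)$. Here $G=(u_i-a)/(\beta\Sigma^2)$, and $|b|\le K^C|G|$. The zeros with $\beta\Sigma(y-y_*)>0$ form a curve $y=\zeta(x)$. Implicit differentiation gives $|\zeta'|\le K^C|G|^{-1/2}$ and $|\zeta''|\le K^C|G|^{-3/2}$.

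By (\ref{AB}), the equation $\bar y=\zeta(B(x,\bar y))$ is a contraction. Its solution satisfies $|\bar y(x)-y_*|=\sqrt{G/\beta}\,(1+\omega)$, and its first two derivatives are at most $K^C|G|^{1/2}$. So $\phi_{i-1}(x)=A(x,\bar y(x))$ is flat and satisfies (\ref{ind}), with
\begin{equation}\label{rec}
u_{i-1}=\sqrt{u_i-a}\;(1+\omega).
\end{equation}
The constants do not accumulate. If we define $d_{i-1}$ as the value of $\phi_{i-1}-\phi_*$ at $x_F$, the new bounds in (\ref{ind}) use only (\ref{delta}), (\ref{AB}) and the order of magnitude of $\partial_y\Delta_{\phi_i}$ on $\zeta$.

Pulling back $dy-\phi_i'dx$ multiplies the weight by $\partial_y\Delta_{\phi_i}\cdot(1-\zeta'B_y)/A_y$. Hence the weights satisfy
\begin{equation}\label{wei}
w_{i-1}=2u_{i-1}w_i(1+\omega),\qquad u_nw_n=\beta\Sigma^2y_YE(Y)(1+\omega).
\end{equation}

\medskip\noindent{\em The new fold.}
On $[0.8,\infty)$ the map $u\mapsto\sqrt{u-a}$ contracts $\log u$ by a factor at most $0.6$. Its fixed point is $\bar u(a)=\frac12+\sqrt{\frac14-a}$. So for some $n\le C\log(m/\eta)$ we have $u_0=\bar u(a)+O(\eta)$, and then
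$$\beta\Sigma^2\delta_{\phi_0}=a+\psi-u_0(1+\omega)=1-\bar u(a)^2+O(\eta).$$
This function has opposite signs at $a=\pm1/10$. It thus has a zero for each $h$, and all its zeros have $a=O(\eta)$ and $u_0=1+O(\eta)$. The weights have a common sign, so Lemma \ref{meln} applies. As in Lemma \ref{ext}, the zero set is a covering of $\mathcal B$, and one sheet gives $F'$. This also proves (B).

At a zero, (\ref{rec}) gives $u_{i+1}/u_i=u_ie^{O(\eta)}$. Hence $u_0\cdots u_{n-1}=u_ne^{O(n\eta)}$, and by (\ref{wei})
$$w_0=2^n\beta\Sigma^2y_YE(Y)e^{O(n\eta)}.$$
Both $\beta$ and $\gamma$ are multiplied by $w_0(1+\omega)$, and $|w_0|\ge|w_n|\ge2$. Substituting $\beta\gamma\Sigma^2=-\psi/(x_W\lambda^m)$ in $E(F')=-\gamma_{F'}x_Y/y_Y$ proves (A).
\end{dem}

\section{Uniform control of the expansions.}\label{s6}

Let $\sigma_*<-1$ be the unstable eigenvalue of $f_*$. The next lemma is where its sign is essential.

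\begin{lema}\label{poly}
There is $\delta_0>0$ with the following property. For every large $n$ there are $R\in[e^n,e^{Cn}]$ and an even integer $\nu\le4e^{-n}R$ such that, for each real $v$ with $|v|\le R$, some integers $q_1,\dots,q_\nu$ of modulus at most $Cn$ satisfy
$$|\sigma^{q_1}+\dots+\sigma^{q_\nu}-v|\le e^{-n}\quad\mbox{whenever }|\sigma-\sigma_*|\le\delta_0.$$
The constants $\delta_0$ and $C$ depend only on $\sigma_*$.
\end{lema}

\begin{dem}
Let $T(u)$ be the Taylor polynomial of degree $n-1$ of $u^{-n}$ at $u=-1$. The moduli of its coefficients, in powers of $u$, add up to at most $8^n$. So
$$p_\pm(u)=u^n\big(\pm T(u)+8^n(1+u)^n\big)$$
has nonnegative coefficients, in degrees $n$ to $2n$, with sum at most $32^n$. Moreover $p_\pm\mp1$ vanishes to order $n$ at $-1$. By Schwarz' lemma, $|p_\pm(u)\mp1|\le(256|1+u|)^n$ for $|1+u|\le1$.

Put $\tau=|\sigma_*|$ and fix an odd $d$ with $\tau^d\ge100$. Consider the polynomial $|v|\,p_\pm((\sigma/\tau)^d)$ in $\sigma$, where $\pm$ is the sign of $v$. It has nonnegative coefficients with sum at most $e^{-n}R$. Write it as $\Pi_1+\Pi_2$, where $\Pi_1$ has nonnegative integer coefficients and those of $\Pi_2$ lie in $[0,1)$.

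The Laurent polynomial $\Pi_2\cdot p_+((\tau/\sigma)^{3d})$ has exponents between $-5dn$ and $-dn$. Its coefficients are nonnegative, with sum at most $e^{C_1n}$, where $C_1$ depends only on $\sigma_*$. Round them down to get $\Pi_3$. For $\sigma$ near $\sigma_*$ this changes the value by $O(50^{-n})$.

Take $R=e^{(C_1+1)n}$. Then $\Pi_1+\Pi_3$ is a sum of at most $2e^{-n}R$ powers of $\sigma$. It differs from $v$ by at most $(C\delta_0)^n+O(50^{-n})$, which is less than $e^{-n}/2$ if $\delta_0$ is small. Add very negative powers, of exponent $O(n)$, until there are exactly $\nu$ terms.
\end{dem}

We take the initial neighborhood so small that $|\sigma-\sigma_*|\le\delta_0$ on it.

A {\em label} of a loop or fold $V$ is a monomial $\alpha\lambda^{-a}\sigma^{-b}$. The integers $a,b$ do not depend on $f$, and the {\em coefficient} $\alpha$ is a constant times a power of $\kappa$. The {\em error} of $V$ is the logarithm of the ratio between $E(V)$ and its label; this ratio is required to be positive. The {\em size} of $V$ is the largest of $|a|$, $|b|$ and its length. The quantities (\ref{kappa}) are evaluated on the hypersurface of the fold.

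\begin{defi}\em
A {\em system of level $j$} consists of a fold $F$, a loop $Y$, four loops $Z_\alpha$ with $\alpha\in\{-1,2,1/2,1/\kappa\}$, and an odd integer $N\ge j^4$, such that, with $K=e^{N/j^2}$:
\begin{description}
\item[(H1)] $F$ is $K$-regular, $\kappa^2>0$, and the five loops are $K$-regular on $S(F,1/K)$.
\item[(H2)] $F$ and $Z_\alpha$ have size at most $N$, and labels with coefficients $1$ and $\alpha$ respectively. The label of $Y$ is $\lambda^{-N}\sigma^{-N'}$. The errors $e_F,e_\alpha,e_Y$ have modulus at most $2^{-j}$ on $S(F,1/K)$.
\item[(H3)] $N'\ge(3+j^{-1/2})N$, and $Y$ has length at most $(2-j^{-1/2})N$.
\end{description}
\end{defi}

Since $|E(Y)|\ge1/K$, we also have $N'\le CN$. The point of the next proposition is that $\mathcal B$ does not shrink.

\begin{prop}\label{step}
There is $j_0$, depending only on the initial neighborhood, such that each system of level $j\ge j_0$ gives two systems of level $j+1$ over the same ball $\mathcal B$. They satisfy $jN\le N_+\le e^{C\sqrt j}N$ and $\|\mu_{F_+}-\mu_F\|_{C^1}\le1/K$. Their slabs $S(F_+,1/K_+)$ are disjoint and contained in $S(F,1/K)$.

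If $\log N\le j^2$, there is moreover a sink on the new slabs, with period between $N$ and $CN$ and eigenvalues $O(2^{-j})$. It does not continue along any path that leaves $S(F,1/K)$.
\end{prop}

\begin{dem}
We call a term {\em negligible} if it is bounded by $e^{C\sqrt j}4^{-j}$. As $K\ge e^{j^2}$, a sum of $e^{C\sqrt j}$ terms $O(1/K)$ is negligible. All formulas for errors below hold up to negligible terms.

We extend the fold a bounded number of times. Each time, let $L\ge N$ bound the sizes of the current fold, of $Y$ and the $Z_\alpha$, and of the loops and sink constructed so far. We shall always have $L\le j^CN$. We apply Sections \ref{s4} and \ref{s5} with $e^{CL}$ in place of $K$, using runs whose lengths are large multiples of $L$. The new hypersurface then lies deep inside the slab given by Remark \ref{crude}. So the errors of all these loops may be treated as functions of $h$ alone, $\kappa$ changes by a factor $1+O(1/K)$, and the sink persists. To {\em join} loops means to concatenate them with such runs, of length $O(L)$. By Lemmas \ref{conc} and \ref{ext}, labels multiply, with a factor $\sigma^k$ for each run, and errors add.

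Let $Y_i$ be the concatenation of $i\le e^{C\sqrt j}$ copies of $Y$ by the shortest $K$-long runs. It is $K^C$-regular on $S(F,1/K)$, and its error is $ie_Y$. By (H3) its label is
\begin{equation}\label{ballast}
\lambda^{-iN}\sigma^{-b},\qquad 3iN\le b\le CiN .
\end{equation}
Thus, by appending $Y_i$ with $i=O(L/N)$ to a word of size $O(L)$, we can make both exponents $a,b$ of its label larger than any given multiple of $L$. We can also prescribe the parity of $a$, since $N$ is odd. A following run $P^b$ is then long, and it cancels the power of $\sigma$.

\medskip\noindent{\em Step 1. The sink.}
This step is performed only if $\log N\le j^2$. Join $Z_2$, $Z_{1/\kappa}$ and $Y_i$ into a loop $W$. Then
$$\tfrac12\kappa E(F)E(W)=\lambda^{-a}\sigma^{-b}e^{O(i2^{-j})},\qquad a=iN+O(N),\quad b\ge3iN-O(N).$$
If $i$ is a large constant, $m=2a$ and $k=b-2a$ are large multiples of $N$. By (\ref{kappa}) we have $\beta\gamma x_Y=-\frac14\kappa^2E(F)^2$, and $x_W=x_Y(1+O(1/K))$. So the resonance of Proposition \ref{sink} holds with $\eta=C2^{-j}$.

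We obtain the sink, whose period is at least $m$ because its orbit contains the run $P^m$. We also obtain a fold whose label has coefficient $2^n$, with $n\le Cj^2$. Extend this fold by $n$ joined copies of $Z_{1/2}$. The result has coefficient $1$, size at most $j^CN$, and error at most $j^C2^{-j}$. We call it $F$ again, and its error $e_F$.

From now on, a {\em form} is a linear combination, with constant real coefficients, of the six errors $e_F,e_Y,e_{-1},e_2,e_{1/2},e_{1/\kappa}$.

\medskip\noindent{\em Step 2. Loops with coefficients $\kappa^2$ and $2\kappa^2$.}
We shall use Proposition \ref{gadget} with $W'$ beginning with $Y$, so that $y_{W'}/y_Y=1+O(1/K)$, and with $\psi$ near $\pm1$. In the cases below, (\ref{gad}) becomes, with negligible relative error,
\begin{equation}\label{gad2}
E(\Gamma)^2=\kappa^2E(Y)^4\lambda^{-m}\sigma^{2m+q}\,\psi\,\big(1+\sigma^q(\psi-1)\big).
\end{equation}
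The loops exist when the right side is positive, and the sign of $E(\Gamma)$ is at our disposal.

Let $W$ join $Z_{-1}$ and $Y_i$, and let $W'$ join $Y$ and $Z_{-1}$. Choose $k'$ to cancel the accumulated power of $\sigma$, and let $m$ be the accumulated exponent of $\lambda^{-1}$. We choose $i$ so that $m$ is even. Then $\psi=-e^\theta$, with $\theta=e_F+e_{-1}+ie_Y$.

Take $q$ odd, with $|\sigma|^{|q|}$ comparable to $4^j$. With negligible relative error, $\sigma^q\psi(1+\sigma^q(\psi-1))$ equals $|\sigma|^qe^\theta$ if $q<0$, and $2\sigma^{2q}e^{3\theta/2}$ if $q>0$. In each case join two of the resulting loops, with suitable signs. We get:
\begin{itemize}
\item a loop $\Gamma_1$ with coefficient $\kappa^2$ and error $\theta+4e_Y$;
\item a loop $\Gamma_2$ with coefficient $2\kappa^2$ and error $\frac32\theta+4e_Y$.
\end{itemize}
The new fold has coefficient $1$ and error $e_F+2e_{-1}+(i+1)e_Y$.

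\medskip\noindent{\em Step 3. Loops that amplify the errors.}
Let $W_0$ and $W_1$ be loops of the type $Y_i$. Let $W_2,\dots,W_5$ be obtained by joining $Y$, then respectively
$$Z_{-1}Z_{-1},\qquad\Gamma_1Z_{1/\kappa}Z_{1/\kappa},\qquad\Gamma_2Z_{1/\kappa}Z_{1/\kappa}Z_{1/2},\qquad Z_2Z_{1/2},$$
and then some $Y_i$. All of them have coefficient $1$. Let $Y'=Y_{i'}$ with $i'$ odd. Extend the fold by the loops
$$W_0,\,Y',\,Y',\;W_1,\,Y',\,Y',\;\dots,\;W_5,\,Y',\,Y',\;Y,$$
choosing each run between them to cancel the power of $\sigma$ accumulated so far. By (\ref{ballast}) these runs can all be made long. Call the new fold $\widehat F$. It has coefficient $1$, and its error is a form $\Phi_0$ with coefficients at most $j^C$.

At each of these runs Proposition \ref{gadget} applies, with $m$ the accumulated exponent of $\lambda^{-1}$ and $\psi=e^\theta$, where $\theta$ is the accumulated error. Let $m_l,\theta_l$ be these values at the run between the two copies of $Y'$ that follow $W_l$. At the two neighboring runs they are $m_l\pm i'N$ and $\theta_l\pm i'e_Y$.

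The $\theta_l$ are forms with coefficients at most $j^C$. Conversely, each of the six errors is a linear combination of $\theta_0,\dots,\theta_5$ with coefficients at most $j^C$. Indeed $\theta_1-\theta_0$ is a positive integer multiple of $e_Y$. Then
$$\theta_2-\theta_1,\qquad\theta_0,\qquad\theta_3-\theta_2,\qquad\theta_4-\theta_3,\qquad\theta_5-\theta_4$$
determine successively $e_{-1}$, $e_F$, $e_{1/\kappa}$, $e_{1/2}$ and $e_2$.

Let $|q|\le C\sqrt j$. For $\psi=e^\theta$ we have
$$\log\big(\psi(1+\sigma^q(\psi-1))\big)=(1+\sigma^q)\theta$$
up to a negligible term. As $\lambda$ and $\sigma$ are negative, the right side of (\ref{gad2}) is positive exactly when $q\equiv m\pmod2$. If $q\equiv m_l$, take two loops at the middle run. Otherwise take one at each neighboring run, which is possible because $i'N$ is odd. Join the two loops, with suitable signs, to two copies of $Z_{1/\kappa}$. In both cases we get a loop $\Gamma_{l,q}$ of size at most $j^CN$, with coefficient $1$ and error
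\begin{equation}\label{amp}
(1+\sigma^q)\,\theta_l+4e_Y+2e_{1/\kappa}.
\end{equation}
The exponent of $\lambda$ in its label does not depend on $q$.

\medskip\noindent{\em Step 4. Cancellation of a form.}
Take $R$ and $\nu$ from Lemma \ref{poly} with $n=\lceil\sqrt j\,\rceil$. Given $v_0,\dots,v_5\in[-R,R]$, choose for each $v_l$ the exponents $q_1,\dots,q_\nu$, and join the $6\nu$ corresponding loops $\Gamma_{l,q}$. By (\ref{amp}) the error is
$$\sum_{l=0}^5(v_l+\nu)\,\theta_l+6\nu(4e_Y+2e_{1/\kappa})+O\big(j^Ce^{-\sqrt j}2^{-j}\big).$$
The terms containing $\nu$ do not depend on the $v_l$, and $\nu\le4e^{-\sqrt j}R$. By Step 3, there is thus a constant $C_2$ with the following property, for large $j$. For every form $\Phi$ with coefficients at most $R/j^{C_2}$, we can choose the $v_l$ so that the joined loop $V_\Phi$ has error within $2^{-j-2}$ of $-\Phi$.

The loop $V_\Phi$ has coefficient $1$ and size at most $\nu j^CN$. Its exponent of $\lambda$ is even, because $\nu$ is. By Remark \ref{crude} and Lemma \ref{conc}, it is $e^{j^CN}$-regular, and has the stated error, on a slab of width $e^{-j^CN}$ around $\widehat F$.

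\medskip\noindent{\em Step 5. The new systems.}
Let $i$ be the largest even integer with $i+1\le R/j^{C_2}$. Define
\begin{itemize}
\item $Y_+$ by joining $Y_i$, $V_{(i+1)e_Y}$ and $Y$;
\item $Z_{\alpha,+}$ by joining $Z_\alpha$ and $V_{e_\alpha}$;
\item $F_+=\widehat FP^kV_{\Phi_0}$, where $k\le j^CN$ is so large that the hypersurface of $F_+$ lies deep inside the slab of Step 4.
\end{itemize}
Since $Y_+$ begins and ends with $Y$, replacing $Y$ by $Y_+$ in (\ref{kappa}) has a negligible effect. So all the new errors are at most $2^{-j-1}$.

The number $\nu j^C/i$ tends to $0$ faster than any power of $j$. The new exponent $N_+=(i+1)N+O(\nu j^CN)$ is odd, and it satisfies the stated bounds. The runs inside $Y_i$ have length $O(N/j^2)$. Hence $N'/N$, and the ratio of the length of $Y$ to $N$, change by $O(j^{-2})$. This is less than $j^{-1/2}-(j+1)^{-1/2}$ for large $j$, which proves (H3).

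Next, $\log K_+=N_+/(j+1)^2$ is much larger than $\nu j^CN$. The latter bounds the sizes of $F_+$ and $Z_{\alpha,+}$, and the logarithms of the regularity constants of all the new loops. The numbers $|\beta|,|\gamma|,|\ell_F(X)|$ have only increased. This proves (H1) and (H2), and shows that $S(F_+,1/K_+)$ lies in all the slabs used.

Each extension of the fold moved its hypersurface by less than $e^{-N}$ in $C^1$. Finally, use both $k$ and $k+1$ in the definition of $F_+$. By Lemma \ref{ext}, the two hypersurfaces lie on opposite sides of that of $\widehat F$, at distance at least $e^{-j^CN}\gg1/K_+$. So their slabs are disjoint.
\end{dem}

\section{Proof of Theorem \ref{main}.}\label{s7}

{\em The first system.} Put $j=j_0$ and $\eta=2^{-j}$. Let $F$ and $T$ be the fold and the loop given by (ii). Lengthening $T$ by one iterate of $f^p$ changes the sign of $x_T$. So we may assume that $\kappa^2>0$ with respect to $T$. All extensions of $F$ in this paragraph and the next two are made with runs as long as we please. The given family therefore keeps crossing the hypersurface transversally, at a parameter in $(-\varepsilon/2,\varepsilon/2)$.

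Fix a large $q_0$. Apply Proposition \ref{gadget} with $W=W'=Y=T$, with $q=q_0$ and $q=q_0+1$, and with $m$ so large that $\psi$ is very small. Choose the parity of $k'$ so that $E(F)\Sigma<0$. Then $\Xi$ is as close as we like to $\sigma^{-q}-1$. We obtain loops $\Gamma,\Gamma'$, each available with either sign, such that
$$|E(\Gamma')/E(\Gamma)|=|\sigma|e^{\eta'},\qquad0<|\eta'|<\eta/10 .$$
Let $g_1$ be the map at which the family crosses the new hypersurface. Concatenate a fixed number, larger than $1+\log|\sigma|/|\eta'|$, of these loops, and vary how many of them are $\Gamma'$. At $g_1$, the logarithm of the modulus of the expansion then takes values $\eta/10$-dense modulo $\log|\sigma|$. So for each real $\alpha\ne0$ there is a loop whose expansion at $g_1$ is $\alpha\sigma^{-b}e^{\theta}$, with $b\in\mathbb Z$ and $|\theta|<\eta/5$.

Taking $\alpha=1/\lambda(g_1)$ we get $Y$, with provisional label $\lambda^{-1}\sigma^{-b}$. It ends with $T$, so $\kappa^2>0$. We then get the four loops $Z_\alpha$, and a loop with $\alpha=1/E(F)$, by which we extend the fold. Let $g_2$ be the new crossing point of the family. If the last run is long enough, all six errors are less than $\eta/4$ at $g_2$. By continuity this holds in a neighborhood of $g_2$, where all the objects have some fixed regularity constant.

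By Dirichlet's theorem there are arbitrarily large even integers $a_0,b_0$ with $|\log(\lambda^{a_0}\sigma^{b_0})|<\eta/4$ at $g_2$. Give $Y$ the label with $N=a_0+1$ and $N'=b_0+b$. As $N\to\infty$, the ratio $N'/N$ tends to $-\log|\lambda|/\log|\sigma|>4$. The eigenvalues are Lipschitz functions of $h$. So the error of $Y$ stays below $\eta$ if we replace $\mathcal B$ by the ball of radius $c\eta/N$ centered at the $h$-coordinate of $g_2$. For large $N$ we have a system of level $j_0$.

From now on $\mathcal B$ is fixed. Its radius is much larger than $1/K=e^{-N/j^2}$. Therefore, for large $N$, every graph within $2/K$ of $\mu_F$ in $C^1$ is crossed by the family exactly once near $g_2$, and transversally. Let $\mathcal U$ be the product of $\mathcal B$ and an interval containing all these graphs.

\medskip\noindent{\em Passage to the limit.}
Iterate Proposition \ref{step}, choosing one of the two systems at each level. Since $\sum_j1/K_j\le2/K_{j_0}$, the functions $\mu_{F_j}$ converge in $C^1$ on $\mathcal B$, uniformly in the choices. The graph $\mathcal M$ of the limit is the intersection of the nested slabs $S(F_j,1/K_j)$.

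Different sequences of choices give disjoint graphs, and the graph depends continuously on the sequence. So the crossing parameters form a Cantor set $J\subset(-\varepsilon,\varepsilon)$, and (A) holds.

We have $\log N_j\le\log N_{j_0}+Cj^{3/2}$, which is at most $j^2$ for all large $j$. Each of these levels gives a sink $s_j$ defined on all of $\mathcal M$, with eigenvalues $O(2^{-j})$ and period between $N_j$ and $CN_j$. As $N_{j+1}\ge jN_j$, the periods are distinct for large $j$. This proves (B).

A path in $\mathcal U$ that starts in $\mathcal M$ and is not contained in it leaves $S(F_j,1/K_j)$ for all large $j$. By Proposition \ref{step}, the corresponding sinks $s_j$ do not continue along it. This proves (C). $\;\;\Box$

\section{Conclusion of the main results.}

{\em Proof of Theorem \ref{t2}:} By Lemma \ref{red} there is a parameter in $(-\varepsilon/2,\varepsilon/2)$ at which (i) and (ii) hold. Apply Theorem \ref{main} at that parameter, with $\varepsilon/2$. $\;\;\Box$

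\medskip\noindent{\em Proof of Theorem \ref{t1}:} After a $C^r$-small perturbation inside $\mathcal N$, we may assume that $f_0$ is $C^\infty$ and that the tangency is quadratic. Embed $f_0$ in a $C^\infty$ generic unfolding contained in $\mathcal N$, and take $t\in J$ from Theorem \ref{t2}.

The chart used in the proof is centered at a $C^\infty$ map, and the direction $X$ is $C^\infty$. Hence $\mathcal M_t\cap\Diff^r(M)$ is the graph of the restriction of a $C^1$ function to the $C^r$ elements of $\mathcal B$. It is a $C^1$ submanifold of codimension one in $\Diff^r(M)$, and it contains $f_t$. Its part over a small convex $C^r$ neighborhood of the $h$-coordinate of $f_t$ is arc-connected and lies in $\mathcal N$. The sinks continue along it by (B). $\;\;\Box$

\medskip\noindent{\em Proof of Corollary \ref{cor}:} By (A), the $d$-parameter family is transversal to $\mathcal M_t$ at $f_t$, for each $t\in J$. The leaves depend continuously on $t$ in the $C^1$ topology. By the Implicit Function Theorem their preimages form, near one of these parameters, the required lamination. $\;\;\Box$

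\end{document}
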